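\documentclass[a4paper,10pt]{scrartcl}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{q}{Question}
\numberwithin{equation}{section}

\title{Fractional Brownian fluctuations for random walks in slowly mixing Gaussian environments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

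\begin{abstract}
Avena and Thomann (2012) predicted from simulations that slow mixing of a dynamic random environment can make a random walk non-diffusive. Outside models with a special structure, non-diffusive scaling limits have been obtained only by tuning the parameters together with the scale. In a slowly mixing environment even the law of large numbers is generally unknown.

We solve both problems for Gaussian environments on $\bZ\times\bZ^d$, $d\geq1$, whose space-time correlations decay like a power $-a$ of the distance, where $a>0$ may be arbitrarily small. The walk has bounded steps and follows an arbitrary local rule. No ellipticity, monotonicity or weak coupling is assumed. We prove that it has a deterministic velocity, with fluctuations of order at most $n^{H+o(1)}$, where $H=\max\{1-a/2,1/2\}$.

For $a<1$ we show that the leading fluctuation is the sum of the environment along a straight line, multiplied by the derivative of the velocity with respect to the mean of the environment. The scaling limit is therefore a fractional Brownian motion with Hurst index $1-a/2$.
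\end{abstract}

\section{Introduction and main results}

\subsection{Background and outline}

Let $d\geq 1$ and let $\Phi=(\Phi(t,x))$ be a stationary real random field, indexed by time $t\in\bZ$ and space $x\in\bZ^d$. Fix an integer $b\geq1$, put $\Lambda=\{-b,\dots,b\}^d$, and let $F\colon\bR^\Lambda\times[0,1]\to\Lambda$ be measurable. The \emph{random walk in the dynamic environment} $\Phi$ with \emph{rule} $F$ is given by $X_0=0$ and
\begin{equation}\label{eq walk}
X_{t+1}=X_t+F\big((\Phi(t,X_t+y))_{y\in\Lambda},\,U_t\big),
\end{equation}
where $(U_t)_{t\in\bZ}$ are i.i.d.\ uniform variables, independent of $\Phi$. In words, the walker inspects the present state of the environment around it and then takes a bounded random step. We write $\bP$ for the joint law of $\Phi$ and $U$.
\medskip

Such walks are well understood when the environment forgets its past uniformly. The cone-mixing condition of Comets and Zeitouni \cite{CZ} gives a law of large numbers \cite{AHR}, and quantitative conditions of this type give Brownian limits \cite{RV,BV}. Without uniformity, Blondel, Hil\'ario and Teixeira \cite{BHT} proved a law of large numbers for nearest-neighbour walks on $\bZ$, provided that space-time boxes decouple with a polynomial exponent larger than $8$. They also showed by an example that ergodicity is not enough. Allasia \cite{All} extended their method to bounded steps on $\bZ$. In general dimension, and under a random Markov property, Allasia, Baldasso, Blondel and Teixeira \cite{ABBT} obtained a law of large numbers for decoupling exponents larger than $1$ and a central limit theorem for exponents larger than $2$. For some conservative particle systems there are results that use monotonicity in dimension one \cite{HKT,CP} or transience in high dimension \cite{BV2}.
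\medskip

Slow mixing is expected to change the scaling limit. Avena and Thomann \cite{AT} conjectured this for the exclusion process. Jara and Menezes \cite{JM} found a fractional Brownian component for a walk on that process, in a regime where the rates vary with the scale. Fractional Brownian limits for tracers in random flows were proved by Fannjiang and Komorowski \cite{FK} and by Komorowski and Ryzhik \cite{KR}, with the amplitude of the random part of the flow tending to zero. At fixed parameters, Baldasso, Hil\'ario, Kious and Teixeira \cite{BHKT} proved lower bounds on the fluctuations of symmetric walks on $\bZ$. They point out that results for non-uniformly mixing environments tend to be model specific, perturbative, restricted to exponential mixing, or silent about fluctuations.
\medskip

This leaves the problem of finding the velocity and the scaling limit of a general walk \eqref{eq walk}, at fixed parameters, in an environment whose correlations are not summable in time. We solve it for Gaussian environments with power-law correlations in space-time. Theorem \ref{thm lln} gives the law of large numbers, however small the power. Theorem \ref{thm linear} and Corollary \ref{cor fbm} identify the fluctuations throughout the non-summable range $0<a<1$. The exclusion process is not covered by these results.
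\medskip

The main difficulty is that the law of the environment seen from the walker is unknown, and could be biased on every scale. Our key observation is the following. Split the past into dyadic time intervals, and centre the information revealed in each interval at a point chosen \emph{before} that interval begins. The resulting field has exactly the unbiased Gaussian law. A path with bounded steps is almost linear on most scales, so linear extrapolation gives centres close to the true position. The remaining error is a cheap Cameron--Martin shift of the future.

\subsubsection*{Outline}
Subsection \ref{sec env} describes the environments and Subsection \ref{sec results} contains the main results. Two intermediate results are stated in Subsection \ref{sec memory}. Section \ref{sec prelim} collects Gaussian estimates, Section \ref{sec proofs} contains the proofs, and Section \ref{sec questions} lists some questions.

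\subsection{Gaussian environments with long memory}\label{sec env}

Put $D=d+1$, let $|\cdot|$ be the supremum norm, and fix $a\in(0,D)$. From now on $\Phi$ is a centred stationary Gaussian field on $\bZ^D$ with covariance
\[
\Gamma(z)=\bE[\Phi(0)\Phi(z)]=\int e^{ik\cdot z}f(k)\,dk,
\]
where $dk$ is the uniform probability measure on the torus $[-\pi,\pi]^D$. We assume that $f$ is smooth on the torus away from $0$ and that, for every multi-index $\alpha$,
\begin{equation}\label{eq A}
f(k)\geq c|k|^{a-D},\qquad |\partial^\alpha f(k)|\leq C_\alpha|k|^{a-D-|\alpha|}.
\end{equation}
Here $|\alpha|$ is the order of $\alpha$. For convergence in law we also need
\begin{equation}\label{eq B}
\Gamma(z)=\Gamma_\infty(z)+o(|z|^{-a}),\qquad |z|\to\infty,
\end{equation}
with $\Gamma_\infty$ continuous on $\bR^D\setminus\{0\}$ and homogeneous of degree $-a$. Both conditions hold for the lattice fractional Gaussian fields,
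\[
f(k)=\Big(\sum_{j=1}^D(1-\cos k_j)\Big)^{-(D-a)/2}.
\]
For $d\geq2$ and $a=d-1$ this is the Gaussian free field on $\bZ^D$.
\medskip

Positive constants $c,C,\delta,\dots$ may depend on $d$, $b$, $f$ and on the parameters of the statement in which they occur. They never depend on the rule $F$. We write $\|\cdot\|_p$ for the norm of $L^p(\bP)$, and
\[
H=\max\{1-a/2,\,1/2\}.
\]

\subsection{Main results}\label{sec results}

\begin{thm}\label{thm lln}
Assume \eqref{eq A}. For every rule $F$ there is a $v\in\bR^d$ such that, for all $p\in[1,\infty)$ and $\varepsilon>0$,
\[
\|X_n-nv\|_p\leq C_{p,\varepsilon}\,n^{H+\varepsilon},\qquad n\geq1 .
\]
In particular, $X_n/n\to v$ almost surely.
\end{thm}

For $h\in\bR$, let $v(h)$ be the velocity in the environment $\Phi+h$. It exists because adding $h$ amounts to changing the rule. We keep writing $v=v(0)$ and define, with integer parts taken coordinatewise,
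\[
S_n=\sum_{t=0}^{n-1}\Phi(t,\lfloor tv\rfloor).
\]

\begin{thm}\label{thm linear}
Assume \eqref{eq A} with $a<1$. For every rule $F$ the function $h\mapsto v(h)$ is continuously differentiable. Moreover, there is a $\delta>0$ such that, for all $p\in[1,\infty)$,
\[
\|X_n-nv-v'(0)S_n\|_p\leq C_p\,n^{H-\delta},\qquad n\geq 1.
\]
\end{thm}

The variable $S_n$ is Gaussian, with standard deviation of exact order $n^H$. It does not involve the variables $U_t$. Thus, on the scale $n^H$, the position of the walker is determined by the environment alone.

\begin{cor}\label{cor fbm}
Assume \eqref{eq A} and \eqref{eq B} with $a<1$. Let $B^H$ be a standard real fractional Brownian motion with Hurst index $H=1-a/2$. Then, in law for locally uniform convergence,
\[
\Big(\frac{X_{\lfloor nt\rfloor}-ntv}{n^H}\Big)_{t\geq0}\Longrightarrow\big(\sigma\,v'(0)\,B^H_t\big)_{t\geq0},
\qquad\text{where }\sigma^2=\frac{2\,\Gamma_\infty(1,v)}{(1-a)(2-a)}>0 .
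\]
\end{cor}

The vector $v'(0)$ can vanish, for instance if the rule ignores the environment. The next corollary shows that non-degenerate limits occur for the most commonly studied rule, however strongly it is coupled to the environment.

\begin{cor}\label{cor example}
Let $d=1$ and assume \eqref{eq A} and \eqref{eq B} with $a<1$. Fix $0\leq p_-<p_+\leq1$. Let the walk take steps $\pm1$, stepping to the right with probability $p_+$ if $\Phi(t,X_t)+h>0$ and with probability $p_-$ otherwise. Then the set of $h$ for which the limit in Corollary \ref{cor fbm} is non-degenerate is open and non-empty. The corresponding velocities cover almost every point of $(2p_--1,2p_+-1)$.
\end{cor}

\subsection{Concentration and loss of memory}\label{sec memory}

We deduce the theorems from two propositions, both valid under \eqref{eq A}. The first is Theorem \ref{thm lln} with a poor exponent.

\begin{prop}\label{prop rough}
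There is a $\theta_0\in(H,1)$ such that, for every rule $F$ and a suitable $v\in[-b,b]^d$, we have $\|X_n-nv\|_p\leq C_p n^{\theta_0}$ for all $p\in[1,\infty)$ and $n\geq1$.
\end{prop}

The idea is that a walker with two possible velocities could switch between them at almost any moment and at little cost. It would then switch so often that neither velocity could persist. This resembles the classical argument against phase coexistence in one dimension; see also Johansson, \"Oberg and Pollicott \cite{JOP} for a related uniqueness result for $g$-measures.
\medskip

Let $\cF_t=\sigma(\Phi(s,x),U_s\colon s<t,\ x\in\bZ^d)$, so that $X_t$ is $\cF_t$-measurable. Let $X^x$ be the walk started from $x$ at time $0$.

\begin{prop}\label{prop forget}
For every $\theta\in(\theta_0,1)$ there is an $\eta\in(0,1)$ with the following property. Let $\ell\geq1$ and $\tau=\lfloor\ell^{1-\eta}\rfloor$. For every $p$, with probability at least $1-C_p\ell^{-p}$, the conditional laws given $\cF_0$ of
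\[
X^x_\ell-X^x_\tau\qquad\text{and}\qquad X_\ell-X_\tau
\]
are within total variation distance $\ell^{-\eta}$ for all $|x|\leq\ell^\theta$.
\end{prop}

The proof is by repeated coupling attempts based on Cameron--Martin shifts, in the spirit of the asymptotic couplings used for stochastic PDEs \cite{Hai}. Proposition \ref{prop forget} allows us to replace pieces of the walk by walks started from deterministic points. These are functionals of a Gaussian field with long memory and, as in Taqqu's reduction principle \cite{Taq}, their linear part dominates.

\section{Preliminaries}\label{sec prelim}

The letters $r,\rho,R$ always denote elements of $\{1,2,4,\dots\}$. We write $\nabla^\alpha$ for iterated forward differences on $\bZ^D$ and $\nabla_1,\dots,\nabla_d$ for the first differences in space. Further, $\Theta_{t,x}m=m(t+\cdot,x+\cdot)$ and $\langle g,m\rangle=\sum_zg(z)m(z)$.

An event depending on a large parameter $\ell$ holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $C_p\ell^{-p}$ for every $p$. We write $Y\prec A$ if $\|Y\|_p\leq C_{p,\varepsilon}\ell^\varepsilon A$ for all $p<\infty$ and $\varepsilon>0$. Such a bound is preserved by conditional expectations and by maxima over polynomially many variables.

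\subsection{Gaussian inequalities}

We use three classical facts. For the first see \cite{Led}, and for the others see \cite[Chapters 4, 5 and 14]{Jan}.

\begin{description}
\item[(G1)] If $\psi$ is an $L$-Lipschitz function of a standard Gaussian vector, then $\bP(\pm(\psi-\bE\psi)\geq s)\leq e^{-s^2/2L^2}$. By Jensen's inequality, a seminorm $M$ of such a vector is $\|M\|_2$-Lipschitz. Hence $\bE\exp(cM^2/\|M\|_2^2)\leq2$.
\item[(G2)] Let $\Psi$ be a centred Gaussian field, let $\xi$ be in its closed linear span, and put $u=\Cov(\xi,\Psi(\cdot))$. The law of $\Psi+u$ has density $\exp(\xi-\|\xi\|_2^2/2)$ with respect to that of $\Psi$. Their total variation distance is $\bP(|\mathcal N|\leq\|\xi\|_2/2)$, with $\mathcal N$ standard normal.
\item[(G3)] Let $V,W$ be closed subspaces of a Gaussian space, and suppose that the orthogonal projection from $V$ to $W$ has norm at most $s$. If $Y$ is in the $j$th Wiener chaos of $V$ and $p\geq2$, then $\|\bE[Y\mid\sigma(W)]\|_p\leq(s\sqrt{p-1})^j\|Y\|_2$.
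\end{description}

\subsection{Shifting the environment}

The map $\Phi(z)\mapsto e^{ik\cdot z}$ identifies the closed linear span of $\Phi$ with a subspace of $L^2(f\,dk)$. For a finitely supported $u\colon\bZ^D\to\bR$, let $\xi_u$ be the variable corresponding to $\hat u/f$, where $\hat u(k)=\sum_zu(z)e^{ik\cdot z}$. Then
\begin{equation}\label{eq xi}
\Cov(\xi_u,\Phi(z))=u(z),\qquad \|u\|_\cH^2:=\|\xi_u\|_2^2=\int|\hat u|^2f^{-1}\,dk .
\end{equation}
If $u$ vanishes at negative times, then $\xi_u$ is independent of $\cF_0$.

\begin{lem}\label{lem bumps}
\begin{description}
\item[a)] Suppose that, for finitely many $r$, the function $u_r$ is supported in a cube of side $Cr$ and satisfies $|\nabla^\alpha u_r|\leq A_rr^{-a/2-|\alpha|}$ for $|\alpha|\leq D$. Then $\|\sum_ru_r\|_\cH^2\leq C\sum_rA_r^2$.
\item[b)] There is a $c_1>0$ such that, if $w\geq2$ and $u$ is finitely supported and vanishes at times $t\geq w/2$, then $\|\xi_u-\bE[\xi_u\mid\cF_w]\|_2\leq Cw^{-c_1}\sum_z|u(z)|$.
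\end{description}
\end{lem}

\begin{proof}
a) Summation by parts gives $|\hat u_r(k)|\leq CA_rr^{D-a/2}(1+r|k|)^{-D}$. Put $\omega(s)=s^{D-a/2}(1+s)^{-D}$. By \eqref{eq A},
\[
\Big\|\sum_ru_r\Big\|_\cH^2\leq C\int\Big(\sum_rA_r\,\omega(r|k|)\Big)^2|k|^{-D}\,dk .
\]
Since $\sum_r\omega(r|k|)\leq C$ and $\int\omega(r|k|)|k|^{-D}dk\leq C$, the claim follows from the Cauchy--Schwarz inequality.

b) By \eqref{eq A}, $1/f\leq C|k|^{D-a}$ and the gradient of $1/f$ is bounded by $C|k|^{D-a-1}$. So $1/f$ is H\"older continuous. Its Fej\'er mean $P$ of degree $\lfloor w/2\rfloor$ therefore satisfies $\sup|1/f-P|\leq Cw^{-c_1}$. The trigonometric polynomial $\hat uP$ corresponds to an $\cF_w$-measurable variable. Its distance from $\hat u/f$ in $L^2(f\,dk)$ is at most $Cw^{-c_1}\sup|\hat u|$.
\end{proof}

During its first $n$ steps the walk reads the environment only in the cone
\[
\cC_n=\{(t,x)\colon 0\leq t<n,\ |x|\leq b(t+1)\}.
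\]
Let $Q_r=\{(t,x)\colon r/4\leq t+1\leq4r,\ |x|\leq4br\}$. For a function $m$ defined at times $t\geq0$, set
\[
[m]_r=\max_{|\alpha|\leq D}\ r^{a/2+|\alpha|}\max_{Q_r}|\nabla^\alpha m|,\qquad \tn{m}_n^2=\sum_{r\leq2n}[m]_r^2 .
\]
Choose a smooth $\psi$, supported in $[1/2,2]$, with $\sum_r\psi(s/r)=1$ for $s\geq1$. Choose a smooth $\tilde\psi$, supported in $[-3,3]^d$ and equal to $1$ on $[-2,2]^d$. Put $\varphi_r(t,x)=\psi((t+1)/r)\,\tilde\psi(x/(br))$. Then $\sum_{r\leq2n}\varphi_rm$ vanishes at negative times and equals $m$ on $\cC_n$. The function $\varphi_rm$ satisfies the hypothesis of Lemma \ref{lem bumps}a) with $A_r=C[m]_r$. This follows from the Leibniz rule for large $r$ and is trivial for bounded $r$. Hence, for every finite set $I$ of scales,
\begin{equation}\label{eq extension}
\Big\|\sum_{r\in I}\varphi_rm\Big\|_\cH^2\leq C\sum_{r\in I}[m]_r^2 .
\end{equation}
Together with \eqref{eq xi}, this gives
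\begin{equation}\label{eq duality}
|\langle g,m\rangle|\leq C\,\|\langle g,\Phi\rangle\|_2\,\tn{m}_n\qquad\text{for all $g$ supported in }\cC_n .
\end{equation}

\subsection{Predicting the environment}

For a time interval $J=[s,t)$, define the field
\[
\Phi^J=\bE[\Phi\mid\cF_t]-\bE[\Phi\mid\cF_s].
\]
The second term is omitted if $s=-\infty$, and the first is $\Phi$ if $t=\infty$. These fields are Gaussian and stationary in space, and they are independent for disjoint intervals. The field $\Phi^J$ is independent of $\cF_s$ and vanishes before time $s$.

\begin{lem}\label{lem smooth}
Let $J=[s,t)$ with $t<\infty$. Let $Q$ be a cube of $L^D$ points, all with time coordinate at least $t+L-1$. Then, for every $\alpha$,
\[
\big\|\max_Q|\nabla^\alpha\Phi^J|\big\|_2\leq C_\alpha L^{-a/2-|\alpha|}\min\{1,|J|/L\}^{1/2}.
\]
\end{lem}

\begin{proof}
Cutting the Fourier integral at $|k|\approx1/|z|$ and integrating by parts, we obtain from \eqref{eq A} that
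\begin{equation}\label{eq cov}
|\nabla^\alpha\Gamma(z)|\leq C_\alpha(1+|z|)^{-a-|\alpha|}.
\end{equation}
Let $z=(j,0)$ with $j\geq0$, and put $V_\alpha(j)=\Var\bE[\nabla^\alpha\Phi(z)\mid\cF_0]$. Split the function $y\mapsto(\nabla^\alpha\Gamma)(z-y)$ by a smooth dyadic partition of unity centred at $z$. Only pieces of scale $r\geq(1+j)/2$ meet the negative times. By \eqref{eq cov} and Lemma \ref{lem bumps}a), the piece of scale $r$ has $\cH$-norm at most $C_\alpha r^{-a/2-|\alpha|}$. So, for $g$ finitely supported at negative times, \eqref{eq xi} gives
\[
|\Cov(\nabla^\alpha\Phi(z),\langle g,\Phi\rangle)|\leq C_\alpha(1+j)^{-a/2-|\alpha|}\|\langle g,\Phi\rangle\|_2 .
\]
This means that $V_\alpha(j)\leq C_\alpha(1+j)^{-a-2|\alpha|}$.

The function $V_\alpha$ is non-increasing, and $\Var\nabla^\alpha\Phi^J(t+j,x)=V_\alpha(j)-V_\alpha(j+|J|)$. By telescoping, the average of this variance over $Q$ is at most $\min\{1,|J|/L\}V_\alpha(L-1)$. To pass from averages to the maximum, apply
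\[
\max_Q|m|^2\leq C\sum_{\alpha'\in\{0,1\}^D}L^{2|\alpha'|-D}\sum_Q|\nabla^{\alpha'}m|^2
\]
to $m=\nabla^\alpha\Phi^J$. This inequality is obtained by using $\max|m|\leq L^{-1}\sum|m|+\sum|\nabla m|$ in one coordinate at a time.
\end{proof}

We record the consequences that we need. Each is obtained by covering the region concerned with boundedly many cubes. If $J$ has right endpoint $1-L\leq0$, then cubes of side comparable to $\max\{L,r\}$ give, uniformly in $n$,
\begin{equation}\label{eq old}
\big\|\,\tn{\nabla_i\Phi^J}_n\big\|_2\leq C/L,\qquad \big\|\,\tn{\Phi^J}_n\big\|_2\leq C(|J|/L)^{1/2}.
\end{equation}
If $L\geq n$ and $m=\Phi^{(-\infty,-L)}$, then
\begin{equation}\label{eq remote}
\big\|\,\tn{m}_n\big\|_2\leq C(n/L)^{a/2},\qquad \big\|\,\tn{m-m(0)}_n\big\|_2\leq C(n/L)^{1+a/2}.
\end{equation}

Next, let $J_\rho=[1-2\rho,1-\rho)$. The intervals $J_\rho$, $\rho\leq R$, partition $[1-2R,0)$. Put $c_0=\min\{a,1\}/4$ and $\kappa(s)=\min\{s,1/s\}^{c_0}$. For a given $n$, define the seminorm
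\[
M_\rho(m)=\sum_{r\leq2n}\frac1{\kappa(r/\rho)}\Big([m]_r+\rho\max_{i\leq d}\max_{|y|\leq4b\rho}[\nabla_i\Theta_{0,y}m]_r\Big).
\]

\begin{lem}\label{lem scales}
Uniformly in $n$ and $\rho$, we have $\|M_\rho(\Phi^{J_\rho})\|_2\leq C$. Moreover, take finitely many functions $m_\rho$ and points $|y_\rho|\leq4b\rho$, and put $\mu=\sum_\rho(\Theta_{0,y_\rho}m_\rho-m_\rho)$. Then, for $r\leq 2n$,
\begin{equation}\label{eq recentre}
[\mu]_r\leq C\sum_\rho\kappa(r/\rho)\frac{|y_\rho|}\rho M_\rho(m_\rho),\qquad
\tn{\mu}_n^2\leq C\sum_\rho\frac{|y_\rho|^2}{\rho^2}M_\rho(m_\rho)^2,
\end{equation}
and also $\tn{\sum_\rho m_\rho}_n^2\leq C\sum_\rho M_\rho(m_\rho)^2$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem smooth} with $L=\max\{\rho,r/4\}$. For $m=\Phi^{J_\rho}$, the bracket in the definition of $M_\rho$ has $L^2$-norm at most $C(r/\rho)^{a/2}$ if $r\leq\rho$, and at most $C(\rho/r)^{1/2}$ if $r>\rho$. Both are bounded by $C\kappa(r/\rho)^2$, which proves the first claim. The bound on $[\mu]_r$ follows by writing each translation as a sum of unit steps. The two remaining bounds follow from the Cauchy--Schwarz inequality, since $\kappa(r/\rho)$ has bounded sums in both $r$ and $\rho$.
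\end{proof}

\section{Proofs}\label{sec proofs}

\subsection{Proof of Proposition \ref{prop rough}}

We start with a deterministic fact. It combines the square function estimate for Lipschitz functions (see Dorronsoro \cite{Dor}) with the John--Nirenberg argument.

\begin{lem}\label{lem linear}
Let $(x_t)_{t\in\bZ}$ satisfy $|x_{t+1}-x_t|\leq b$, and put $\beta_\rho(t)=|x_t-2x_{t-2\rho}+x_{t-4\rho}|/\rho$. For every $\eta>0$ there is a $\delta>0$ such that, for all $n\geq R\geq2$,
\[
\#\Big\{0\leq t<n\colon\sum_{\rho\leq R}\beta_\rho(t)^2>\eta\log R\Big\}\leq CnR^{-\delta}.
\]
\end{lem}

\begin{proof}
For a dyadic interval $I$, let $\beta(I)$ be the average of $\beta_{|I|}(t)^2$ over $t\in I$. The function $\beta_\rho$ is the norm of a convolution of the increments of $x$. The Fourier multiplier of this convolution is bounded by $C\min\{\rho|k|,(\rho|k|)^{-1}\}$, and the squares of these bounds have bounded sum over $\rho$. Fix a dyadic interval $I_0$ and apply Plancherel's identity to the increments within distance $4|I_0|$ of it. This gives
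\begin{equation}\label{eq carleson}
\sum_{I\subset I_0}|I|\,\beta(I)\leq C|I_0| .
\end{equation}

Let $W(t)$ be the sum of $\beta(I)$ over the dyadic intervals $I\ni t$ with $|I|\leq R$. Then $W(t)^j$ is at most $j!$ times the sum of $\beta(I_1)\cdots\beta(I_j)$ over the chains $I_1\supset\dots\supset I_j\ni t$ of such intervals. Sum over $t$ and use \eqref{eq carleson} $j$ times, starting with the smallest interval. This shows that $W^j$ has average at most $j!\,C^j$ on each dyadic interval of length $R$. So $e^{cW}$ has average at most $2$ there.

We have $\beta_\rho\leq4b$ and $|\beta_\rho(t+1)-\beta_\rho(t)|\leq4b/\rho$. Hence $\beta_{|I|}(t)^3\leq C\beta(I)$ for all $t\in I$. Since $\beta_\rho^2\leq\varepsilon^2+\beta_\rho^3/\varepsilon$ for every $\varepsilon>0$, we get
\[
\sum_{\rho\leq R}\beta_\rho(t)^2\leq C\varepsilon^2\log R+CW(t)/\varepsilon .
\]
Take $\varepsilon$ with $C\varepsilon^2\leq\eta/2$ and apply Markov's inequality to $e^{cW}$.
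\end{proof}

Set $X_t=0$ for $t<0$. The predicted environment, as seen from the walker, is
\[
m_t=\Theta_{t,X_t}\Phi^{(-\infty,t)} .
\]
The next lemma says that $m_t$ is usually close to any set that is not too unlikely for the unbiased prediction $m_0$.

\begin{lem}\label{lem typical}
For every $\eta>0$ there is a $\delta\in(0,1/8]$ with the following property. Let $r^5\leq n\leq r^6$, and let $\cS$ be a Borel set of functions with $\bP(m_0\in\cS)\geq r^{-\delta}$. Put $\dist(m)=\inf_{m'\in\cS}\tn{m-m'}_r$. Then w.o.p.\ as $r\to\infty$, uniformly in $n$ and $\cS$,
\[
\#\{0\leq t<n\colon\dist(m_t)^2\geq\eta\log r\}\leq Cnr^{-\delta}.
\]
\end{lem}

\begin{proof}
Take $R=r^2$. For $\rho\leq R$ define
\[
\hat X^t_\rho=2X_{t-2\rho}-X_{t-4\rho},\qquad \Psi^t_\rho=\Theta_{t,\hat X^t_\rho}\Phi^{t+J_\rho}.
\]
The point $\hat X^t_\rho$ is known when the interval $t+J_\rho$ begins. By stationarity in space, $\Psi^t_\rho$ is independent of $\cF_{t+1-2\rho}$ and has the law of $\Phi^{J_\rho}$. It is also $\cF_{t+1-\rho}$-measurable. Therefore $(\Psi^t_\rho)_{\rho\leq R}$ has the law of $(\Phi^{J_\rho})_{\rho\leq R}$, is $\cF_t$-measurable, and is independent of $\cF_{t-2R}$.

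We have
\[
m_t=\sum_{\rho\leq R}\Theta_{0,X_t-\hat X^t_\rho}\Psi^t_\rho+\Theta_{t,X_t}\Phi^{(-\infty,t+1-2R)} .
\]
By \eqref{eq remote}, (G1) and a union bound over times and positions, w.o.p.\ the last term has $\tn{\cdot}_r$-seminorm at most $1$ for all $0\leq t<n$. Let $\beta_\rho(t)$ be as in Lemma \ref{lem linear} for the path $X$. Let $M^t_\rho=M_\rho(\Psi^t_\rho)$, with $r$ in place of $n$ in the definition of $M_\rho$. By \eqref{eq recentre}, for every $A>0$,
\begin{equation}\label{eq three}
\dist(m_t)^2\leq C+C\dist\Big(\sum_\rho\Psi^t_\rho\Big)^2+C\sum_\rho\big((M^t_\rho)^2-A\big)_++CA\sum_\rho\beta_\rho(t)^2 ,
\end{equation}
where $C$ does not depend on $A$. Fix $\eta'>0$ small compared with $\eta$.

By the decomposition above at $t=0$, the variable $\dist(\sum_\rho\Psi^t_\rho)$ is at most $1$ with probability at least $r^{-\delta}/2$, for large $r$. It depends on finitely many coordinates of each $\Psi^t_\rho$. Write these as linear images of independent standard Gaussian vectors. By Lemma \ref{lem scales} and (G1), the variable is a $C$-Lipschitz function of these vectors. The lower tail bound in (G1) controls its mean, and then the upper tail bound gives
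\[
\dist\Big(\sum_\rho\Psi^t_\rho\Big)^2\leq C\delta\log r
\]
except with probability $r^{-\delta}$. Here $r$ is large and $C$ does not depend on $\delta$.

The variables $M^t_\rho$, $\rho\leq R$, are independent, and there are at most $C\log r$ of them. By Lemma \ref{lem scales} and (G1), $\bE\exp(c((M^t_\rho)^2-A)_+)\leq1+2e^{-cA}$. So, for a sufficiently large $A=A(\eta')$,
\[
\sum_\rho\big((M^t_\rho)^2-A\big)_+\leq\eta'\log r
\]
except with probability $r^{-c\eta'/2}$.

Let $E_t$ be the event that one of the last two displays fails. For small $\delta$ we have $\bP(E_t)\leq2r^{-\delta}$. These events are independent along each residue class modulo $2R$, and each class has at least $r^3/4$ elements in $[0,n)$. By Hoeffding's inequality, w.o.p.\ at most $3nr^{-\delta}$ of them occur. Finally, for small $\delta$, Lemma \ref{lem linear} shows that $A\sum_\rho\beta_\rho(t)^2\leq\eta'\log r$ for all but $Cnr^{-\delta}$ times $t$. Inserting these bounds in \eqref{eq three} proves the lemma.
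\end{proof}

\begin{proof}[Proof of Proposition \ref{prop rough}]
Fix a coordinate vector $e$, a large $r$, an $n\in[r^5,r^6]$ and a slope $s$ with $|s|\leq b+1$. Put $Z_t=X_t\cdot e-st$ and
\[
A_t=\{Z_{t-j}\geq Z_t\text{ for }1\leq j\leq r\},\qquad B_t=\{Z_{t+j}>Z_t\text{ for }1\leq j\leq r\}.
\]
Let $N_A$ and $N_B$ count the times $t\in[0,n)$ at which these events occur. The increments of $Z$ are bounded. The function $t\mapsto\min_{0\leq j\leq t}Z_j$ can drop at a time $t\geq r$ only if $A_t$ occurs. The function $t\mapsto\min_{t\leq j\leq n}Z_j$ can rise after a time $t\leq n-r$ only if $B_t$ occurs. Hence
\begin{equation}\label{eq records}
-C(N_A+r)\leq Z_n\leq C(N_B+r).
\end{equation}
Moreover, $B_t$ and $A_{t'}$ are incompatible if $t<t'\leq t+r$. Therefore
\begin{equation}\label{eq sparse}
\#\{0\leq t<n\colon A_t\cap B_t\text{ occurs}\}\leq n/r+1 .
\end{equation}

Let $G(m)$ be the probability of $B_0$ in the environment $m+\Phi^{[0,\infty)}$. Then $\bP(B_t\mid\cF_t)=G(m_t)$. By \eqref{eq extension}, (G2) and the Cauchy--Schwarz inequality, there is a $C_*$ such that
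\begin{equation}\label{eq harnack}
G(m)^2\leq G(m')\exp\big(C_*\tn{m-m'}_r^2\big)\qquad\text{for all }m,m'.
\end{equation}
Let $\delta_1$ be given by Lemma \ref{lem typical} for $\eta=1/(4C_*)$, and let $\delta_2$ be given by it for $\eta=\delta_1/(2C_*)$. We distinguish two cases.

Suppose first that $\bP(B_0)\geq2r^{-\delta_1}$. Then $\cS=\{G\geq r^{-\delta_1}\}$ satisfies $\bP(m_0\in\cS)\geq r^{-\delta_1}$. By Lemma \ref{lem typical} and \eqref{eq harnack}, w.o.p.\ we have $G(m_t)\geq r^{-2\delta_1-1/4}\geq r^{-1/2}$ for all but $Cnr^{-\delta_1}$ times $t$. The variables $1_{A_t}(1_{B_t}-G(m_t))$ are martingale differences along each residue class modulo $r$. By Azuma's inequality and \eqref{eq sparse}, w.o.p.
\[
\sum_{0\leq t<n}1_{A_t}G(m_t)\leq3n/r .
\]
Thus $N_A\leq Cnr^{-\delta_1}$, and \eqref{eq records} gives $Z_n\geq-Cnr^{-\delta_1}$ w.o.p.

Suppose next that $\bP(B_0)<2r^{-\delta_1}$. Then $\cS=\{G\leq4r^{-\delta_1}\}$ satisfies $\bP(m_0\in\cS)\geq1/2$. By Lemma \ref{lem typical} and \eqref{eq harnack}, w.o.p.\ we have $G(m_t)\leq2r^{-\delta_1/4}$ for all but $Cnr^{-\delta_2}$ times $t$. Put $\delta=\min\{\delta_1/4,\delta_2\}$. Azuma's inequality, now applied to $1_{B_t}-G(m_t)$, gives $N_B\leq Cnr^{-\delta}$. Hence $Z_n\leq Cnr^{-\delta}$ w.o.p.

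The probability $\bP(B_0)$ is non-increasing in $s$. It equals $1$ for $s<-b$ and $0$ for $s\geq b$. Let $s_r\in[-b,b]$ be the slope that separates the two cases. Using the slopes $s_r\pm1/r$, we find that w.o.p.
\[
|X_n\cdot e-ns_r|\leq Cnr^{-\delta}.
\]
The choice $n=r^6$ is admissible for both $r$ and $2r$, so $|s_r-s_{2r}|\leq Cr^{-\delta}$. Hence $s_r$ is within $Cr^{-\delta}$ of a limit, which we call $v\cdot e$. It follows that $|X_n-nv|\leq Cn^{1-\delta/6}$ w.o.p.\ as $n\to\infty$. Since $|X_n|\leq bn$, this proves the proposition.
\end{proof}

\subsection{Proof of Proposition \ref{prop forget}}

\begin{proof}
Let $\ell$ be large. Put
\[
\lambda=(1-\theta)/16,\qquad N=\lfloor\ell^\lambda\rfloor,\qquad w=\lfloor\ell^{1/2}\rfloor,
\]
and choose $R$ with $\ell^{1-8\lambda}\leq R<2\ell^{1-8\lambda}$. Since $\theta>1/2$,
\begin{equation}\label{eq parameters}
\ell^\theta/R\leq\ell^{-8\lambda},\qquad(w/R)^{1/2}\leq\ell^{-4\lambda},\qquad N(2R+w)\leq6\ell^{1-7\lambda}.
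\end{equation}
A small $\varepsilon>0$ will be chosen below. In this proof $\tn{\cdot}=\tn{\cdot}_\ell$, and $M_\rho$ is defined with $n=\ell$.

Call $(\Phi,U)$ \emph{regular} if the following hold for all $0\leq T\leq\ell$ and $|y|,|y'|\leq3b\ell$.
\begin{enumerate}
\item If $0\leq s\leq T-\ell^\varepsilon$, then the walk started from $y$ at time $s$ is within $(T-s)^\theta$ of $y+(T-s)v$ at time $T$.
\item If $J=[s,t)$ with $s\in\{-\infty,0,1,\dots\}$ and $0\leq t\leq T$, then, with $L=T-t+1$,
\[
\tn{\Theta_{T,y}\Phi^J-\Theta_{T,y'}\Phi^J}\leq\frac{|y-y'|}L\log\ell,\qquad
\tn{\Theta_{T,y}\Phi^J}\leq\Big(\frac{|J|}L\Big)^{1/2}\log\ell .
\]
\end{enumerate}
By Proposition \ref{prop rough}, \eqref{eq old}, (G1) and a union bound, $(\Phi,U)$ is regular w.o.p. By Markov's inequality, w.o.p.\ the conditional probability of regularity given $\cF_0$ is at least $1-1/\ell$. Fix such a past, and fix $|x|\leq\ell^\theta$.

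We construct two continuations $\Phi$ and $\Phi'$ of this past, each with the correct conditional law. They carry walks $X$ and $X'$, started from $0$ and $x$, which use the same variables $U_t$. The construction has at most $N$ rounds. Put $T_j=j(2R-1+w)-w$. Round $j$ consists of a \emph{waiting period} $[T_j+1-2R,T_j)$ followed by a \emph{window} $[T_j,T_j+w)$. We describe one round and write $T=T_j$.
\medskip

\emph{The waiting period.} Treat the intervals $J=T+J_\rho$, $\rho\leq R$, in chronological order. If $J$ begins at time $s$, sample $\Phi^J$ and define $\Phi'^J$ by
\[
\Theta_{0,X'_s}\Phi'^J=\Theta_{0,X_s}\Phi^J .
\]
Both fields have the correct conditional law, by stationarity in space. At time $T$, consider the discrepancy
\[
\mu=\Theta_{T,X_T}\Phi^{(-\infty,T)}-\Theta_{T,X'_T}\Phi'^{(-\infty,T)} .
\]
An interval $J$ that begins at time $s$, in this or an earlier waiting period, contributes
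\begin{equation}\label{eq piece}
\Theta_{T,X_T}\Phi^J-\Theta_{T,X_s+X'_T-X'_s}\Phi^J
\end{equation}
to $\mu$. Write $\mu=\mu_1+\mu_2$, where $\mu_1$ is the contribution of the intervals $T+J_\rho$ with $\rho\leq\ell^\varepsilon$.

For these intervals put $\Psi_\rho=\Theta_{T,X_s}\Phi^{T+J_\rho}$, with $s=T+1-2\rho$. Given the earlier rounds, $\Psi_\rho$ has the law of $\Phi^{J_\rho}$. By Lemma \ref{lem scales} and Markov's inequality, the event
\[
E_j=\Big\{\sum_{\rho\leq\ell^\varepsilon}M_\rho(\Psi_\rho)^2\leq C\varepsilon\log\ell\Big\}
\]
has conditional probability at least $1/2$, for a suitable $C$. The term \eqref{eq piece} is a difference of two translates of $\Psi_\rho$, each by at most $2b\rho$. So on $E_j$, by \eqref{eq recentre},
\begin{equation}\label{eq near}
\tn{\mu_1}^2\leq C\varepsilon\log\ell,\qquad\sum_{\ell^{2\varepsilon}<r\leq2\ell}[\mu_1]_r^2\leq C\ell^{-2c_0\varepsilon}\log\ell .
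\end{equation}
The constants here do not depend on $\varepsilon$.

Suppose that both continuations are regular. If $T-s\geq\ell^\varepsilon$, the two centres in \eqref{eq piece} differ by at most $2(T-s)^\theta$. We can therefore bound the contributions to $\tn{\mu_2}$ as follows.
\begin{itemize}
\item An interval $T+J_\rho$ with $\rho>\ell^\varepsilon$ contributes at most $C\rho^{\theta-1}\log\ell$.
\item The common past $(-\infty,0)$ contributes at most $C(\ell^\theta/R)\log\ell$. So does each of the at most $CN\log\ell$ intervals of earlier waiting periods.
\item Each earlier window contributes at most $C(w/R)^{1/2}\log\ell$, however it was coupled.
\end{itemize}
By \eqref{eq parameters},
\begin{equation}\label{eq far}
\tn{\mu_2}\leq C\big(\ell^{-\varepsilon(1-\theta)}+\ell^{-3\lambda}\big)\log^2\ell .
\end{equation}

Let $u=\sum_{r\leq2\ell}\varphi_r\mu$, so that $u=\mu$ on $\cC_\ell$. Regard $u$ as a fixed function and split $\xi_u=\xi^{(1)}+\xi^{(2)}$, where $\xi^{(1)}=\bE[\xi_u\mid\cF_w]$. We claim that, for small $\varepsilon$ and some $\eta_1>0$, the event $E_j$ and the regularity of both continuations imply
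\begin{equation}\label{eq promising}
\|\xi^{(1)}\|_2^2\leq\tfrac12\lambda\log\ell,\qquad\|\xi^{(2)}\|_2\leq\ell^{-\eta_1}.
\end{equation}
The first bound follows from \eqref{eq extension}, \eqref{eq near} and \eqref{eq far}. For the second, put $u_0=\sum_{r\leq\ell^{2\varepsilon}}\varphi_r\mu_1$. The same three inequalities bound $\|u-u_0\|_\cH$ by a negative power of $\ell$. The function $u_0$ is supported on at most $C\ell^{2D\varepsilon}$ points, all at times below $w/2$, and $|u_0|\leq C\|u_0\|_\cH\leq C\log\ell$. By Lemma \ref{lem bumps}b), it contributes at most $C\ell^{2D\varepsilon-c_1/2}\log\ell$ to $\|\xi^{(2)}\|_2$. This proves the claim.
\medskip

\emph{The window.} If $E_j$ fails, sample the fields of the window independently and go to the next round. If $E_j$ holds but \eqref{eq promising} fails, \emph{abort} the construction. In the remaining case, put $u^{(i)}=\Cov(\xi^{(i)},\Phi(\cdot))$, so that $u=u^{(1)}+u^{(2)}$. The variable $\xi^{(1)}$ lies in the closed span of $\Phi^{[0,w)}$. By (G2), a maximal coupling achieves
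\[
\Theta_{T,X'_T}\Phi'^{[T,T+w)}=\Theta_{T,X_T}\Phi^{[T,T+w)}+u^{(1)}
\]
with probability $\bP(|\mathcal N|>\|\xi^{(1)}\|_2/2)\geq c\ell^{-\lambda/2}$. If this fails, go to the next round. If it succeeds, complete the construction by a second maximal coupling. Since $\xi^{(2)}$ lies in the closed span of $\Phi^{[w,\infty)}$, this achieves
\[
\Theta_{T,X'_T}\Phi'^{[T+w,\infty)}=\Theta_{T,X_T}\Phi^{[T+w,\infty)}+u^{(2)}
\]
with probability at least $1-\ell^{-\eta_1}$. When both couplings succeed, $\Theta_{T,X'_T}\Phi'-\Theta_{T,X_T}\Phi=u-\mu$, which vanishes on $\cC_\ell$. The two walks then take the same steps from time $T$ to time $\ell$.

After an abort, or after $N$ unsuccessful rounds, sample the rest of the two environments independently. An abort implies that one of the continuations is not regular, so it has probability at most $2/\ell$. Given the earlier rounds, each round ends in an abort or in a success of the first coupling with probability at least $c\ell^{-\lambda/2}$. Hence the steps of $X$ and $X'$ agree between times $T_N$ and $\ell$, except with probability at most
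\[
2/\ell+\exp(-cN\ell^{-\lambda/2})+\ell^{-\eta_1}.
\]
By \eqref{eq parameters}, any positive $\eta<\min\{\eta_1,\lambda\}$ has the required property.
\end{proof}

\subsection{Proof of Theorem \ref{thm lln}}

We need a dyadic martingale decomposition of a standard kind; compare \cite{PUW}.

\begin{lem}\label{lem martingale}
Let $p\geq2$ and $0<s\leq1/2$. Let $\bE_k$, $k\in\bZ$, be the conditional expectations of a filtration. Suppose that $\zeta_0,\dots,\zeta_{K-1}$ satisfy $\bE_{k+1}\zeta_k=\zeta_k$, $\|\zeta_k\|_p\leq A$, and $\|\bE_{k-L}\zeta_k\|_p\leq AL^{-s}$ for all $L\geq1$. Then
\[
\Big\|\sum_k\zeta_k\Big\|_p\leq C_pAK^{1-s}\log(2K).
\]
\end{lem}

\begin{proof}
Choose $R$ with $K\leq R<2K$ and write
\[
\zeta_k=(\zeta_k-\bE_{k-1}\zeta_k)+\sum_{\rho<R}(\bE_{k-\rho}-\bE_{k-2\rho})\zeta_k+\bE_{k-R}\zeta_k .
\]
The terms with index $\rho$ are martingale differences along each residue class of $k$ modulo $\rho$. By Burkholder's inequality, their sum over $k$ has norm at most $C_pA\sqrt{K\rho}\,\rho^{-s}\leq C_pAK^{1-s}$. The first terms are treated in the same way, modulo $2$. For the last terms use the triangle inequality.
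\end{proof}

Let $v_\ell(h)$ be the mean of $X_\ell/\ell$ in the environment $\Phi+h$. It is smooth in $h$, by (G2). Define
\[
v_\ell=v_\ell(0),\qquad H'=\max\{1-a,1/2\},\qquad
\chi_\ell=\begin{cases}v_\ell'(0)&\text{if }a<1,\\0&\text{if }a\geq1.\end{cases}
\]
Note that $H'\leq H$, with strict inequality if $a<1$. For $a<1$ we also have
\begin{equation}\label{eq S}
\|S_{j+n}-S_j\|_2\leq Cn^H,\qquad\|S_n\|_2\geq cn^H .
\end{equation}
The first bound follows from \eqref{eq cov}. The second follows from \eqref{eq duality} with $m\equiv1$, because $\tn{1}_n\leq Cn^{a/2}$.

\begin{lem}\label{lem step}
There is a $\nu>0$ with the following property. Suppose that $\gamma\in[H,\theta_0]$ and that $X_\ell-\ell v\prec\ell^\gamma$. Then, uniformly in $\ell\leq n\leq\ell^{1+\nu}$,
\begin{equation}\label{eq step}
X_n-nv-\chi_\ell S_n\prec\ell^\gamma(n/\ell)^{H'},\qquad\chi_\ell S_n\prec\ell^\gamma(n/\ell)^H .
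\end{equation}
\end{lem}

\begin{proof}
Fix $\theta\in(\theta_0,1)$ and let $\eta$ and $\tau$ be as in Proposition \ref{prop forget}. Choose $\nu\leq\eta/2$ with $(1+\nu)\theta_0<\theta$. Let $K=\lfloor n/\ell\rfloor$. For $0\leq k<K$, put $\Delta_k=X_{(k+1)\ell}-X_{k\ell}$. Let $Y_k$ be the displacement in $\ell$ steps of the walk started from $\lfloor k\ell v\rfloor$ at time $k\ell$, in the same environment.
\medskip

We first replace $\Delta_k$ by $Y_k$. Taking a maximum over the possible starting points, we have $\Delta_k-\ell v\prec\ell^\gamma$. If two random vectors $Y,Y'$ have laws at total variation distance $s$, then $|\bE Y-\bE Y'|\leq s^{1/2}(\|Y\|_2+\|Y'\|_2)$. Apply this, conditionally on $\cF_0$, to the two vectors in Proposition \ref{prop forget}, each centred at $(\ell-\tau)v$. Use the hypothesis for the first $\tau$ steps. Since $\gamma\geq1/2$, this gives
\[
\max_{|x|\leq\ell^\theta}\big|\bE[X^x_\ell-x-X_\ell\mid\cF_0]\big|\prec\tau^\gamma+\ell^{\gamma-\eta/2}\leq2\ell^{\gamma-\eta/2}.
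\]
By Proposition \ref{prop rough}, $|X_{k\ell}-\lfloor k\ell v\rfloor|\leq\ell^\theta$ w.o.p. By stationarity, it follows that $\bE[\Delta_k-Y_k\mid\cF_{k\ell}]\prec\ell^{\gamma-\eta/2}$. Burkholder's inequality now yields
\begin{equation}\label{eq replace}
X_{K\ell}-\sum_{k<K}Y_k\prec\sqrt K\,\ell^\gamma+K\ell^{\gamma-\eta/2}\leq2\sqrt K\,\ell^\gamma .
\end{equation}

Next we analyse the variables $Y_k$, one coordinate at a time. Write
\[
Y_0-\ell v_\ell=\langle g,\Phi\rangle+Y^*,
\]
where $\langle g,\Phi\rangle$ is the orthogonal projection onto the span $V$ of $(\Phi(z))_{z\in\cC_\ell}$. Both terms on the right are $\prec\ell^\gamma$. The variable $\bE[Y^*\mid\Phi]$ has components only in the chaoses of $V$ of order at least $2$. Differentiating the density in (G2) gives $\langle g,1\rangle=\ell v_\ell'(0)$. So \eqref{eq duality} implies $\chi_\ell\prec\ell^{\gamma-H}$. With \eqref{eq S}, this proves the second bound in \eqref{eq step}.

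Let $L\geq1$ and $m=\Phi^{(-\infty,-L\ell)}$. For $\tilde g$ supported in $\cC_\ell$ we have $\bE[\langle\tilde g,\Phi\rangle\mid\cF_{-L\ell}]=\langle\tilde g,m\rangle$. By \eqref{eq duality} and \eqref{eq remote},
\begin{equation}\label{eq projection}
\|\langle\tilde g,m\rangle\|_2\leq C\,\|\langle\tilde g,\Phi\rangle\|_2\times\begin{cases}L^{-a/2}&\text{always},\\L^{-1-a/2}&\text{if }\langle\tilde g,1\rangle=0.\end{cases}
\end{equation}
The first case and (G3) give
\begin{equation}\label{eq nonlinear}
\bE[Y^*\mid\cF_{-L\ell}]\prec\ell^\gamma L^{-a}.
\end{equation}
Indeed, for given $p$ the bounds in (G3) can be summed over $j\geq2$ once $L$ is large, and for bounded $L$ there is nothing to prove.

Now put $\zeta_k=Y_k-\ell v_\ell-\chi_\ell(S_{(k+1)\ell}-S_{k\ell})$. After translating $(k\ell,\lfloor k\ell v\rfloor)$ to the origin, this variable becomes $Y^*+\langle g_k,\Phi\rangle$. Here $g_k$ is $g$ minus $\chi_\ell$ times the indicator of a set of $\ell$ points of $\cC_\ell$. We have $\langle g_k,\Phi\rangle\prec\ell^\gamma$, and $\langle g_k,1\rangle=0$ if $a<1$. By \eqref{eq projection} and \eqref{eq nonlinear}, for every value of $a$,
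\[
\zeta_k\prec\ell^\gamma,\qquad\bE[\zeta_k\mid\cF_{(k-L)\ell}]\prec\ell^\gamma L^{-\min\{a,1/2\}}.
\]
Lemma \ref{lem martingale} gives $\sum_k\zeta_k\prec\ell^\gamma K^{H'}$. The incomplete block $[K\ell,n)$ contributes $\prec\ell^\gamma$. Together with \eqref{eq replace}, we obtain
\begin{equation}\label{eq almost}
X_n-nv_\ell-\chi_\ell S_n\prec\ell^\gamma(n/\ell)^{H'}.
\end{equation}

It remains to replace $v_\ell$ by $v$. Take expectations in \eqref{eq almost} at $n=\lfloor\ell^{1+\nu}\rfloor$. This gives $v_n-v_\ell\prec\ell^{\gamma-1-\nu(1-H')}$, and the exponent is negative. Sum along the iterates of $\ell\mapsto\lfloor\ell^{1+\nu}\rfloor$ and use that $v_\ell\to v$. This gives the same bound for $v-v_\ell$. Hence $n(v-v_\ell)\prec\ell^\gamma(n/\ell)^{H'}$ for all $\ell\leq n\leq\ell^{1+\nu}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm lln}]
By Proposition \ref{prop rough}, the hypothesis of Lemma \ref{lem step} holds for $\gamma=\theta_0$. If it holds for $\gamma$, then \eqref{eq step} with $\ell=\lceil n^{1/(1+\nu)}\rceil$ shows that it holds for $(\gamma+\nu H)/(1+\nu)$. The iterates of this map converge to $H$, which proves the moment bound. Almost sure convergence follows from the Borel--Cantelli lemma.
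\end{proof}

\subsection{Proof of Theorem \ref{thm linear}}

\begin{proof}
By Theorem \ref{thm lln}, \eqref{eq step} holds with $\gamma=H$. Let $\ell$ be large and $\ell\leq\ell'\leq2\ell$. Apply \eqref{eq step} to both $\ell$ and $\ell'$ at $n=\lfloor\ell^{1+\nu}\rfloor$ and subtract. The lower bound in \eqref{eq S} gives
\[
\chi_\ell-\chi_{\ell'}\prec\ell^{-\nu(H-H')}.
\]
Since $H'<H$, the sequence $\chi_\ell$ converges to a limit $\chi$, and $\chi_\ell-\chi$ obeys the same bound. Now use \eqref{eq step} with $\ell=\lceil n^{1/(1+\nu)}\rceil$. For every $\delta<\nu(H-H')/(1+\nu)$ we obtain
\[
\|X_n-nv-\chi S_n\|_p\leq C_pn^{H-\delta}.
\]

None of the constants depends on the rule. So $v_\ell(h)$ converges to $v(h)$ uniformly in $h\in\bR$, and $v_\ell'(h)$ converges uniformly as well. Hence $h\mapsto v(h)$ is continuously differentiable and $v'(0)=\chi$.
\end{proof}

\subsection{Proof of Corollaries \ref{cor fbm} and \ref{cor example}}

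\begin{proof}[Proof of Corollary \ref{cor fbm}]
By Theorem \ref{thm linear} with $p>1/\delta$, for each $T>0$ the variable
\[
n^{-H}\max_{j\leq Tn}|X_j-jv-v'(0)S_j|
\]
tends to $0$ in probability. It therefore suffices to treat the Gaussian process $S$. By \eqref{eq B}, two of its summands at time distance $j$ have covariance $(\Gamma_\infty(1,v)+o(1))j^{-a}$, uniformly in their location. Hence $\Var(S_{j+n}-S_j)=(\sigma^2+o(1))n^{2H}$ as $n\to\infty$, uniformly in $j$. This gives convergence of the finite-dimensional distributions of $n^{-H}S_{\lfloor nt\rfloor}$ to those of $\sigma B^H$. The upper bound in \eqref{eq S} gives tightness, by Kolmogorov's criterion. The lower bound gives $\sigma>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor example}]
For fixed $\ell$ we have $v_\ell(h)\to2p_\pm-1$ as $h\to\pm\infty$. Since $v_\ell(h)\to v(h)$ uniformly in $h$, the function $v(h)$ has the same limits. It is continuously differentiable, so its range contains $(2p_--1,2p_+-1)$ and the set $\{h\colon v'(h)\neq0\}$ is open. By Sard's theorem, the image of $\{h\colon v'(h)=0\}$ has Lebesgue measure zero.
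\end{proof}

\section{Open questions}\label{sec questions}

For $a\geq1$ we have bounded the fluctuations by $n^{1/2+o(1)}$, but we have not identified a limit.

\begin{q}
Does the walk satisfy an invariance principle on the scale $\sqrt n$ when $a>1$, and on the scale $\sqrt{n\log n}$ when $a=1$?
\end{q}

Corollary \ref{cor example} does not exclude exceptional levels $h$.

\begin{q}
For the walk of Corollary \ref{cor example}, is $v'(h)>0$ for every $h$? For a general rule with $v'(0)=0$ and small $a$, can the scaling limit be a non-Gaussian Hermite process?
\end{q}

Under \eqref{eq A}, a fluctuation of the environment of diameter $r$ lives for a time of order $r$. In the symmetric exclusion process it lives for a time of order $r^2$, and the analogue of Lemma \ref{lem scales} is not available.

\begin{q}
Does an analogue of Theorem \ref{thm linear} hold for environments that relax diffusively, provided that $v\neq0$?
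\end{q}

\begin{thebibliography}{99}

\bibitem{All} J.~Allasia. Law of large numbers for a finite-range random walk in a dynamic random environment with nonuniform mixing. arXiv:2304.03143.

\bibitem{ABBT} J.~Allasia, R.~Baldasso, O.~Blondel and A.~Teixeira. Random Markov property for random walks in random environments. arXiv:2409.12515.

\bibitem{AHR} L.~Avena, F.~den Hollander and F.~Redig. Law of large numbers for a class of random walks in dynamic random environments. \emph{Electron. J. Probab.} 16 (2011).

\bibitem{AT} L.~Avena and P.~Thomann. Continuity and anomalous fluctuations in random walks in dynamic random environments: numerics, phase diagrams and conjectures. \emph{J. Stat. Phys.} 147 (2012).

\bibitem{BHKT} R.~Baldasso, M.~R.~Hil\'ario, D.~Kious and A.~Teixeira. Fluctuation bounds for symmetric random walks on dynamic environments via Russo--Seymour--Welsh. arXiv:2304.05771.

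\bibitem{BV} S.~A.~Bethuelsen and F.~V\"ollering. Limit laws for random walks in a dynamic path-cone mixing random environment. arXiv:2303.06756.

\bibitem{BV2} S.~A.~Bethuelsen and F.~V\"ollering. Random walks on random walks: non-perturbative results in high dimensions. arXiv:2411.13926.

\bibitem{BHT} O.~Blondel, M.~R.~Hil\'ario and A.~Teixeira. Random walks on dynamical random environments with nonuniform mixing. \emph{Ann. Probab.} 48 (2020).

\bibitem{CZ} F.~Comets and O.~Zeitouni. A law of large numbers for random walks in random mixing environments. \emph{Ann. Probab.} 32 (2004).

\bibitem{CP} G.~Conchon-Kerjan and T.~Palaniappan. Law of large numbers for a random walk on dynamic environments with drift. arXiv:2605.26869.

\bibitem{Dor} J.~R.~Dorronsoro. A characterization of potential spaces. \emph{Proc. Amer. Math. Soc.} 95 (1985).

\bibitem{FK} A.~Fannjiang and T.~Komorowski. Fractional Brownian motion limit for a model of turbulent transport. arXiv:math/9906052.

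\bibitem{Hai} M.~Hairer. Exponential mixing properties of stochastic PDEs through asymptotic coupling. \emph{Probab. Theory Related Fields} 124 (2002).

\bibitem{HKT} M.~R.~Hil\'ario, D.~Kious and A.~Teixeira. Random walk on the simple symmetric exclusion process. \emph{Comm. Math. Phys.} 379 (2020).

\bibitem{Jan} S.~Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.

\bibitem{JM} M.~Jara and O.~Menezes. Symmetric exclusion as a random environment: invariance principle. arXiv:1807.05414.

\bibitem{JOP} A.~Johansson, A.~\"Oberg and M.~Pollicott. Unique Bernoulli $g$-measures. \emph{J. Eur. Math. Soc.} 14 (2012).

\bibitem{KR} T.~Komorowski and L.~Ryzhik. Passive tracer in a slowly decorrelating random flow with a large mean. arXiv:nlin/0607056.

\bibitem{Led} M.~Ledoux. \emph{The Concentration of Measure Phenomenon}. American Mathematical Society, 2001.

\bibitem{PUW} M.~Peligrad, S.~Utev and W.~B.~Wu. A maximal $L_p$-inequality for stationary sequences and its applications. \emph{Proc. Amer. Math. Soc.} 135 (2007).

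\bibitem{RV} F.~Redig and F.~V\"ollering. Random walks in dynamic random environments: a transference principle. \emph{Ann. Probab.} 41 (2013).

\bibitem{Taq} M.~S.~Taqqu. Weak convergence to fractional Brownian motion and to the Rosenblatt process. \emph{Z. Wahrsch. Verw. Gebiete} 31 (1975).

\end{thebibliography}

\end{document}
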